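\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}.}

\title[Reflected beams and glancing rays]{Reflected Gaussian beams and glancing rays: the Melrose--Sj\"ostrand theorem is sharp on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gaussian beam, wave equation, glancing ray, generalized geodesic, billiard}
\subjclass[2020]{35L20, 35A21, 58J47, 37C83}

\begin{document}

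\begin{abstract}
We prove that, on any smooth compact surface with boundary, the two ends of a generalized geodesic can be approximated simultaneously by the ends of an ordinary billiard trajectory of the same length. Contact of infinite order and branching are allowed. Consequently, Gaussian beams with finitely many transversal reflections realize every passage of a singularity from one interior point to another that the Melrose--Sj\"ostrand theorem permits. We also obtain the exact essential norm of the microlocalized Dirichlet wave group, and show that the sojourn times of Lax--Phillips and of Melrose agree for every smooth planar obstacle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Beams and glancing rays}
A Gaussian beam is a high-frequency solution of a wave equation, such as
\[
u_{tt}-c(x)^2\Delta u=0,
\]
that stays concentrated on one ray. Where the ray meets a boundary transversally, the beam can be matched with a second one so that their sum satisfies the Dirichlet condition. Berra, de Hoop and Romero \cite{BHR} used such a matching to build a multi-scale parametrix for the Dirichlet problem. They remove the grazing directions from the data and assume that rays do not come back to the boundary. Transversal returns can be handled by further reflections. Tangential contact is a more serious obstacle, because the matching then breaks down.

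The general description of singularities near a boundary is due to Melrose and Sj\"ostrand \cite{MS1,MS2}. Singularities travel along \emph{generalized geodesics}, which may graze the boundary, glide along it, or reflect infinitely often in finite time. At a contact of infinite order these curves may branch, as Taylor showed \cite{Taylor}. The theorem is an upper bound: it lists the places where a singularity is allowed to go. One would like to know whether a singularity can go to all of them, and whether ordinary reflected beams get there.

Without branching this is easy. Almost every initial condition generates an ordinary billiard trajectory, and by uniqueness these trajectories approximate all the others. With branching, this argument only produces \emph{some} continuation of a given ray, and offers no way to select it.

In this paper we settle the question in dimension two, for an arbitrary smooth boundary and an arbitrary smooth wave speed. The proof does not use a model for the contact. It has four parts.

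\emph{(i) Funnels}. We consider all the rays that start on a short segment of phase space. They need not form a curve, but they form a compact space with the topological properties of a point.

\emph{(ii) Winding}. Two nearby rays turn around each other in a fixed sense, up to a bounded error. If one of them glides or reflects infinitely often, the number of turns is unbounded as their initial conditions approach each other.

\emph{(iii) Length}. Rays with the same two ends can have different lengths. We show by an ergodic argument that length is constant on connected families of such rays. This lets us isolate a set of rays whose lengths are close to the given one.

\emph{(iv) An extremal ray}. Among the rays of that set which join a short initial segment to a short final segment, we choose one that starts as far along the initial segment as possible. If it glided or reflected infinitely often, the rays starting beyond it would wind around it and cross the final segment, against its choice. Hence it is a finite broken geodesic, and these are easy to approximate.

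\subsection{Assumptions and results}
Let $(M,g)$ be a smooth compact Riemannian surface with boundary. This covers a planar domain with wave speed $c$, since $\Delta_g=c^2\Delta$ for $g=c^{-2}dx^2$. The phase space $Y$ is the unit tangent bundle of $M$, with each vector over $\partial M$ identified with its mirror image. We call its points \emph{states}. A \emph{billiard trajectory} is a geodesic with transversal specular reflections, finitely many in bounded time, and no other contact with $\partial M$. Generalized geodesics are those of \cite{MS1} and \cite[\S24.3]{H}. Both are regarded as continuous curves in $Y$, parametrized by arc length.

\begin{theorem}\label{th_main}
Let $\gamma:[0,T]\to Y$ be a generalized geodesic. Then there are billiard trajectories $\gamma_n:[0,T]\to Y$ such that
\[
\gamma_n(0)\to\gamma(0)\qquad\text{and}\qquad\gamma_n(T)\to\gamma(T).
\]
\end{theorem}

Limits of billiard trajectories are generalized geodesics. The theorem therefore says that the time-$T$ relation of Melrose and Sj\"ostrand \emph{equals} the closure of the graph of the billiard flow.

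For the wave equation, let $\Delta_g$ carry the Dirichlet condition and put $U(t)=\exp(-it\sqrt{-\Delta_g})$. We view wavefront sets and principal symbols of order zero as living on the interior states.

\begin{theorem}\label{th_waves}
Let $T>0$. For interior states $\rho,\rho'$ the following are equivalent.
\begin{itemize}
\item[(a)] A generalized geodesic of length $T$ leads from $\rho$ to $\rho'$.
\item[(b)] There is $f\in L^2(M)$, compactly supported in the interior, with $\WF(f)=\{\rho\}$ and $\rho'\in\WF(U(T)f)$.
\item[(c)] There is such an $f$ with $\WF(U(T)f)=\{\rho'\}$, and $f$ is a series of Gaussian packets, each of which evolves as a beam with finitely many transversal reflections.
\end{itemize}
Moreover, let $A,B$ be classical pseudodifferential operators of order zero, with kernels compactly supported in the interior and principal symbols $a,b$. Then
\begin{equation}\label{eq_ess}
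\|B\,U(T)A\|_{\rm ess}=\max_\gamma\,|a(\gamma(0))\,b(\gamma(T))|,
\end{equation}
where $\gamma$ ranges over all generalized geodesics of length $T$.
\end{theorem}

Here (b)$\Rightarrow$(a) is the Melrose--Sj\"ostrand theorem; the new assertion is its converse. Formula \eqref{eq_ess} shows that the converse holds with no loss of energy.

We also note a consequence for scattering. Let $\Omega\subset\R^2$ be the connected exterior of a compact obstacle with smooth boundary. Suppose that the obstacle and the support of $c-1$ lie in the open disc $B_R$. Let $\ell(R)$ and $\ell_{\rm gen}(R)$ be the suprema of the lengths of the billiard trajectories, and of the generalized geodesics, contained in $\overline{B_R}$.

\begin{coro}\label{co_lp}
We have $\ell(R)=\ell_{\rm gen}(R)$. In particular, for $c=1$, local energy decays uniformly if and only if $\ell(R)<\infty$.
\end{coro}

Our proof is two-dimensional, and we make no claim in higher dimensions. It gives no rate of convergence. It also does not assert that $\gamma_n\to\gamma$ at intermediate times; Theorem \ref{th_comp} and Remark \ref{rem_one} state what we obtain in that direction.

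\subsection{Related work}
Reflected Gaussian beams were developed by Ralston \cite{R69,R82}; see also Katchalov, Kurylev and Lassas \cite{KKL}. Ralston and Tiruviluamala \cite{RT} computed what happens to a beam at a grazing point in Friedlander's model. For gliding rays there are precise parametrices when the boundary is strictly convex; see \cite{IS} for a recent one.

Solutions with singularities on a limit of broken rays are constructed in \cite[\S24.5]{H}. This gives the sharpness of the propagation theorem when there is no contact of infinite order. Uniqueness of rays remains a common standing assumption; see for example \cite{AGS}. Burq, Dehman and Le Rousseau \cite{BDL} work without it, and in low regularity. Their lower bounds produce one generalized geodesic from each initial state, and they point out that non-uniqueness at a smooth boundary has not been studied thoroughly. As far as we know, Theorem \ref{th_main} is the first result that reaches every possible final state with no restriction on the contact.

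Lax and Phillips \cite{LP} conjectured that uniform decay is governed by $\ell(R)$. Ralston \cite{R69} showed that it fails if $\ell(R)=\infty$. Morawetz, Ralston and Strauss \cite{MRS} proved decay by multiplier methods, with a special construction for planar obstacles. Melrose \cite{M79} proved it whenever $\ell_{\rm gen}(R)<\infty$; see also \cite{R79,MS2}. What Corollary \ref{co_lp} adds is the equality of the two times, for every smooth obstacle and wave speed.

Several of our tools are classical. Describing reflections by a reaction measure follows Schatzman \cite{Sch}. The topology of solution funnels goes back to Kneser and Aronszajn \cite{Ar}. Monotone winding is a form of Sturm's theory, familiar from twist maps \cite{Ang}. The closing of long orbits in Section \ref{sec_length} is borrowed from Arnold's asymptotic linking number \cite{Arn}.

\subsection{Organization}
Section \ref{sec_rays} introduces rays and their funnels. Winding is studied in Section \ref{sec_wind}, and length in Section \ref{sec_length}. In Section \ref{sec_ext} we state the extremal principle and deduce Theorem \ref{th_main}. The applications to waves are in Section \ref{sec_waves}. The proof of the extremal principle is deferred to Section \ref{sec_proof}. Appendix \ref{app} verifies some elementary facts about rays, and Appendix \ref{app_not} lists the notation.

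\subsection{Notation}
A state is \emph{glancing} if it is tangent to $\partial M$. The inward unit normal is $\nu$. In a collar of a boundary component we write
\[
g=dr^2+G(r,y)^2dy^2,\qquad r\ge0,
\]
where $r$ is the distance to the boundary and $y$ is arc length on it, lifted to $\R$. The length of a curve $\alpha$ is $|\alpha|$. Curves of different lengths are compared by adding the difference of their lengths to their uniform distance in $Y$ after rescaling to $[0,1]$. The principal argument is $\operatorname{Arg}$.

\section{Rays and funnels}\label{sec_rays}

\subsection{Rays}
It is convenient to work with the following class of curves.

\begin{definition}
A \emph{ray} is a Lipschitz curve $x$ in $M$ with $|\dot x|=1$ almost everywhere and
\[
\nabla_t\dot x=\mu\,\nu(x)
\]
in the sense of distributions. Here $\mu\ge0$, the \emph{reaction}, is a measure supported in $\{t:x(t)\in\partial M\}$. A ray on a compact interval is \emph{tame} if the support of $\mu$ is finite.
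\end{definition}

In the collar the equations are
\begin{equation}\label{eq_collar}
\ddot r=GG_r\dot y^2+\mu,\qquad \tfrac{d}{dt}(G^2\dot y)=GG_y\dot y^2,\qquad \dot r^2+G^2\dot y^2=1.
\end{equation}
Thus $\dot y$ and $|\dot r|$ are continuous, and the atoms of $\mu$ are exactly the transversal specular reflections. We identify a ray with the continuous curve that it traces in $Y$.

\begin{lemma}\label{le_basic}
\emph{(i)} Restrictions and reversals of rays are rays. So is the concatenation of two rays, if the first ends at the initial state of the second.

\emph{(ii)} Rays of bounded length form an equicontinuous and compact family. If $g_n\to g$ are conformal metrics converging smoothly, every sequence of $g_n$-rays of bounded length has a subsequence converging to a $g$-ray.

\emph{(iii)} Every generalized geodesic is a ray.
\end{lemma}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

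A state is \emph{regular} if it lies on a billiard trajectory defined for all times. Almost every state is regular, and the billiard flow preserves the Liouville measure; see \cite[Chapter 6]{CFS} and \cite[\S1.3]{SV}. Rays are locally unique at non-glancing states. Hence a ray through a regular state is a piece of its trajectory.

\subsection{Uniqueness for tame rays}
Near a glancing state we use $\tau=\pm y$ as the independent variable, with the sign that makes it increase along rays. By \eqref{eq_collar}, a ray is then a graph $r=r(\tau)\ge0$ with
\begin{equation}\label{eq_graph}
r''=F(\tau,r,r')+m,
\end{equation}
where $F$ is smooth, and $m\geq0$ is supported in $\{r=0\}$ and corresponds to the reaction.

\begin{lemma}\label{le_unique}
Let $\alpha,\beta$ be rays with $\alpha(t_0)=\beta(t_0)$. If $\beta$ has no reaction on $(t_0,t_0+\varepsilon)$, then $\alpha=\beta$ on a right neighborhood of $t_0$. Consequently, a tame ray is the only ray of its length with its initial state.
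\end{lemma}
\begin{proof}
We may assume that the common state is glancing, with coordinate $\tau_0$. The difference $w=r_\alpha-r_\beta$ satisfies $w''=pw+qw'+m_\alpha$, with bounded coefficients and zero Cauchy data at $\tau_0$. Therefore
\[
w(\tau)=\int_{(\tau_0,\tau)} E(\tau,s)\,dm_\alpha(s),
\]
where $E(\tau,s)>0$ for small $\tau-s>0$.

Suppose that $m_\alpha$ does not vanish on a short interval to the right of $\tau_0$, and let $\tau_1\geq\tau_0$ be the infimum of its support there. Just after $\tau_1$ we have $w>0$. Hence $r_\alpha>0$ and $m_\alpha=0$ there. So $\tau_1$ is an atom, and $\alpha$ reflects transversally at $\tau_1$. But the two rays agree up to $\tau_1$, and $\beta$ can only touch the boundary tangentially on this interval. This is a contradiction, so $w=0$.
\end{proof}

\subsection{Funnels}
\begin{lemma}\label{le_funnel}
Let $C\subset Y$ be a compact arc, let $S>0$, and let $X$ be the space of rays $[0,S]\to Y$ that start in $C$. Every point of $C$ is the initial state of such a ray, and every continuous map from $X$ to a compact manifold is homotopic to a constant. In particular:
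\begin{itemize}
\item[(i)] $X$ is connected;
\item[(ii)] every continuous function $X\to\C\setminus\{0\}$ has a continuous logarithm;
\item[(iii)] every complex line bundle over $X\times[0,1]$ is trivial.
\end{itemize}
\end{lemma}
\begin{proof}
Extend $r$ smoothly to $M$ and let $g_n=e^{2\varepsilon_nr}g$. This changes the geodesic curvature $\kappa$ of the boundary to $\kappa-\varepsilon_n$. Choose regular values $\varepsilon_n\to0$ of $\kappa$. Then $g_n$ has no contact of infinite order. Its generalized geodesics are unique and define a continuous flow $\varphi^n_t$ \cite[\S24.3]{H}. We regard it as a flow on $Y$ by rescaling vectors. Limits of its orbits are rays, which gives the first assertion.

For $\alpha\in X$ and $s\in[0,S]$, let $H_n(\alpha,s)$ be the curve equal to $\alpha(t)$ for $t\le s$ and to $\varphi^n_{t-s}(\alpha(s))$ for $t\ge s$. The map $H_n$ is continuous. It is the inclusion of $X$ for $s=S$, and it factors through $C$ for $s=0$. By Lemma \ref{le_basic}, any neighborhood of $X$ in the space of continuous curves contains the image of $H_n$ for large $n$.

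A map from $X$ to a compact manifold extends to such a neighborhood. Composing the extension with $H_n$ deforms the map to one that factors through the contractible set $C$. For (i)--(iii), take as target two points, the circle, and a complex projective space.
\end{proof}

\section{Winding of rays}\label{sec_wind}

\subsection{Charts}
We use two kinds of coordinates $(\tau,\zeta)\in\R\times\C$ on $Y$. In both, $\tau$ increases strictly along rays. The sets $\{\tau=\text{const}\}$ are called \emph{sections}.

Near a non-glancing state we use a \emph{flow box}. We take a smooth disc transverse to the flow at a slightly earlier interior state, with a smooth coordinate $\zeta$. We extend $\zeta$ as a constant along rays and let $\tau$ be the time.

Near the glancing states we use a \emph{collar chart},
\[
\tau=\pm y,\qquad \zeta=(r+ir')^2,
\]
for small $r$ and $|r'|$. Squaring identifies $(0,r')$ with $(0,-r')$, so $\zeta$ maps each section homeomorphically onto a neighborhood of $0$.

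Both kinds of chart are smooth at interior states. The symplectic form orients the sections, and this orientation is preserved by the billiard flow. We fix its sign so that $(r,r')$ is positively oriented, and choose the flow boxes accordingly.

\subsection{Two rays near the boundary}
Given two rays in a collar chart, a \emph{coincidence} is a value of $\tau$ with $r_1(\tau)=r_2(\tau)$.

\begin{lemma}\label{le_wind}
Suppose that $z=\zeta_1-\zeta_2$ does not vanish on a compact interval of $\tau$. Then the interior of the interval contains a finite number $n$ of coincidences, and the increment of $\arg z$ over it is at most $2\pi-n\pi$.
\end{lemma}
\begin{proof}
We have $\operatorname{Im}z=(r_1^2-r_2^2)'$. At a coincidence $\tau_0$ there are two cases. If $r_1=r_2>0$, then $r_1'\neq r_2'$, and $\operatorname{Im}z\ne0$. If $r_1=r_2=0$, then $z=r_2'^2-r_1'^2\neq0$ at $\tau_0$, and
\[
\operatorname{Im}z(\tau)=-2z(\tau_0)(\tau-\tau_0)+o(|\tau-\tau_0|).
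\]
In both cases the coincidence is isolated, and $|r_1^2-r_2^2|$ has negative derivative just before $\tau_0$ and positive derivative just after it.

The coincidences divide the interval into $n+1$ pieces. Let $\epsilon_j$ be the sign of $r_1-r_2$ on the $j$-th piece. Since $2r^2=|\zeta|+\operatorname{Re}\zeta$, adding a positive number to $\zeta$ cannot decrease $r$. Hence $\epsilon_jz\notin(-\infty,0]$ on that piece. A continuous argument $\vartheta$ of $z$ therefore satisfies
\[
\vartheta=k_j\pi+\operatorname{Arg}(\epsilon_jz)
\]
there, for an integer $k_j$.

Just after a coincidence $\operatorname{Im}(\epsilon_jz)>0$, and just before one $\operatorname{Im}(\epsilon_jz)<0$. At the coincidence itself, $\epsilon_jz$ is nonreal in the first case and negative in the second. Thus $k_{j+1}\pi<\vartheta<k_j\pi$ at the $j$-th coincidence. It follows that $k_{n+1}\le k_1-n$, which proves the bound.
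\end{proof}

Let $\beta:[0,L]\to Y$ be a ray that is not tame. Its \emph{first singular time} $t_0\in[0,L]$ is the first accumulation point of the support of its reaction. The state $\beta(t_0)$ is glancing. By Lemma \ref{le_unique}, every ray that starts at $\beta(0)$ agrees with $\beta$ on $[0,t_0]$.

\begin{lemma}\label{le_div}
Let $\alpha_n\to\alpha$ be rays with $\alpha(0)=\beta(0)$. Let $J$ be a small interval that is a neighborhood of $t_0$ in $[0,L]$, and suppose that near the time $t_0$ each $\alpha_n$ is a graph over $\tau(\beta(J))$. Then the number of coincidences of $\alpha_n$ with $\beta$ over this interval tends to infinity.
\end{lemma}
\begin{proof}
Otherwise we pass to a subsequence along which the number is constant and the coincidences converge. Let $I$ be a sufficiently short open interval in $\tau(\beta(J))$ with one end at $\tau(\beta(t_0))$. Along a further subsequence, $r_{\alpha_n}-r_\beta$ has a fixed sign on each compact subinterval of $I$ for large $n$.

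If this sign is negative, then $r_\beta>0$, and $\beta$ has no reaction on $I$. If it is positive, then $\alpha_n$ has no reaction there, so $\alpha$ has none on $I$. In that case $\alpha=\beta$ on $I$, after shortening it. To the left of $t_0$ this was noted above, and to the right it follows from Lemma \ref{le_unique} with the roles of the rays exchanged.

So $\beta$ has no reaction in a punctured neighborhood of $t_0$, contrary to the definition of $t_0$.
\end{proof}

\subsection{A tube around a ray}
\begin{lemma}\label{le_tube}
Let $\beta:[0,L]\to Y$ be a ray that is not tame, and fix charts around $\beta(0)$ and $\beta(L)$. There are a disc $D\subset\C$ centered at $0$ and a continuous map $\Psi:[0,L]\times D\to Y$, with $\Psi(t,0)=\beta(t)$ and the following properties.
\begin{itemize}
\item[(i)] Locally, $(t,z)$ are coordinates on $Y$, and $t$ increases strictly along rays.
\item[(ii)] At $t=0$ and $t=L$, the disc $\Psi(t,D)$ lies in a section of the given chart, and $z=\zeta-\zeta(\beta(t))$. Near the first singular time, $\Psi$ is given by the same formula in a collar chart.
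\item[(iii)] There is a constant $C_\beta$ such that, along any piece of a ray that is lifted by $\Psi$ and avoids $z=0$, the increment of $\arg z$ is at most $C_\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
The glancing times of $\beta$ form a compact set, and away from it the contacts with the boundary are isolated. We can therefore divide $[0,L]$ into finitely many intervals, each mapped into one chart, with $\beta$ in the interior of $M$ at the division points. We arrange that the first and last charts are the given ones and that every glancing time lies in a collar interval. Since $y$ is a real variable, one collar chart covers an arbitrarily long glide.

On each interval, let $\Psi(t,z)$ be the state with $\tau=\tau(\beta(t))$ and $\zeta=\zeta(\beta(t))+z$. Near a division point the two definitions are smooth tubular coordinates along a geodesic, with the same transverse orientation. We join them smoothly on a short interval where $\beta$ stays in the interior.

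On such an interval, rays satisfy $dz/dt=v(t,z)$ with $v$ smooth and $v(t,0)=0$. Hence $\arg z$ has bounded derivative. In a flow box $z$ is constant along rays, and in a collar chart Lemma \ref{le_wind} applies. This proves (iii).
\end{proof}

\section{Length on connected families}\label{sec_length}

\begin{prop}\label{pr_length}
Let $\mathcal Z$ be a compact connected set of rays with a common initial state and a common final state. Then all rays in $\mathcal Z$ have the same length.
\end{prop}

For a smooth family of geodesics this is the first variation formula. Since $\mathcal Z$ need not contain any path, we measure length by counting crossings instead.

\begin{proof}
For curves $\alpha$ and $c$, let $N(\alpha,c)$ be the number of pairs of times at which they are at the same point of $M$. Meetings on $\partial M$ are counted twice. Let $K\subset Y$ be the compact set of states visited by the rays of $\mathcal Z$ and by their reversals.

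\step{1}{Crofton's formula}
Let $c_\rho$ be the trajectory of a regular state $\rho$. With $d\rho$ the Liouville measure,
\begin{equation}\label{eq_crofton}
\int_YN(\alpha,c_\rho|_{[0,1)})\,d\rho=4|\alpha|
\end{equation}
for every ray $\alpha$. Indeed, the flux of $d\rho$ through an interior element of $\alpha$ of length $ds$ is $ds\int_0^{2\pi}|\sin\theta|\,d\theta=4\,ds$. At a boundary element only the incoming half of the directions contributes, and the double count compensates for this.

\step{2}{Stability of the count}
Let $c$ be a closed curve that is $C^1$ and lies in the interior, except for finitely many transversal specular reflections at non-normal incidence. Suppose that its states avoid $K$, and that it misses the two common endpoints in $M$. We claim that $N(\cdot,c)$ is locally constant on $\mathcal Z$, and hence constant.

Interior meetings are transversal, so they are stable. Near a reflection, $c$ is a graph $r=V(y)$ with $V(y_0)=0$ and one-sided slopes $\pm v$, where $v>0$. Let $\alpha\in\mathcal Z$ meet $c$ at this point. There $|\dot r|\neq v|\dot y|$ for $\alpha$, because $c$ avoids $K$. Consider $f=r-V(y)$ along a ray close to $\alpha$, on a short fixed time interval around the meeting.

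If $|\dot r|>v|\dot y|$, the ray reflects exactly once. The function $f$ decreases strictly before the reflection and increases strictly after it. It is positive at the ends and nonpositive at the reflection.

If $|\dot r|<v|\dot y|$, then $y$ is monotone. The function $f$ increases strictly until $y=y_0$ and then decreases strictly. It is negative at the ends and nonnegative at $y=y_0$.

In either case there are two interior meetings or one boundary meeting. The local count is always $2$, which proves the claim.

\step{3}{Closing long trajectories}
Fix $\alpha,\beta\in\mathcal Z$. A regular trajectory that meets $K$ contains a ray of $\mathcal Z$ or its reversal, and so passes through one of finitely many states. Therefore, for almost every $\rho$, the trajectory $c_\rho$ avoids $K$, misses the two endpoints, and has no normal incidence. We may also assume that $\rho$ is interior. By Poincar\'e recurrence, we may assume that $c_\rho(R_k)\to\rho$ for some times $R_k\to\infty$.

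Close up $c_\rho|_{[0,R_k]}$ by interpolating between $c_\rho(R_k+t)$ and $c_\rho(t)$ on a short fixed interval around $t=0$. For large $k$ the resulting curve is admissible in Step 2. The interpolating arcs converge in $C^1$ to a piece of $c_\rho$, which is transversal to $\alpha$ and $\beta$. So they meet these rays a bounded number of times, and
\[
N(\alpha,c_\rho|_{[0,R_k)})-N(\beta,c_\rho|_{[0,R_k)})=O(1),\qquad k\to\infty.
\]
By Birkhoff's theorem and \eqref{eq_crofton}, the averages $R^{-1}N(\alpha,c_\rho|_{[0,R)})$ converge almost everywhere to a function with integral $4|\alpha|$. The same holds for $\beta$. The two limits agree almost everywhere, so $|\alpha|=|\beta|$.
\end{proof}

\section{Extremal chords}\label{sec_ext}

\subsection{The extremal principle}
Fix $T>0$, two states $\rho,\rho'$, and a chart around each. Let $\Sigma$ and $\Sigma'$ be the sections through them. Let
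\[
C=[\rho,\rho_1]\subset\Sigma,\qquad C'=[\rho',\rho_1']\subset\Sigma'
\]
be short straight segments in the coordinate $\zeta$. A \emph{chord} is a ray that starts in $C$ and ends in $C'$. For a ray $\alpha$ that starts in $C$, we let $\sigma(\alpha)\in[0,1]$ be the affine parameter of $\alpha(0)$, with $\sigma=1$ at $\rho_1$. We assume the following, for some $\eta\in(0,T/4)$.
\begin{itemize}
\item[(H1)] No chord of length at most $2T$ starts at $\rho_1$ or ends at $\rho_1'$.
\item[(H2)] No ray that starts in $C$ meets $C$ at a time in $(0,2\eta]$.
\item[(H3)] $\W$ is a nonempty compact set of chords. It is open in the set of all chords, and its elements have lengths in $(T-\eta,T+\eta)$.
\end{itemize}

\begin{prop}\label{pr_ext}
Under \emph{(H1)--(H3)}, every chord that maximizes $\sigma$ on $\W$ is tame.
\end{prop}

The proof is in Section \ref{sec_proof}. We first show how it yields a more precise form of Theorem \ref{th_main}.

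\subsection{Approximation by billiard trajectories}
\begin{theorem}\label{th_comp}
Let $\rho,\rho'\in Y$ and $T>0$. Every connected component of the space of rays of length $T$ from $\rho$ to $\rho'$ contains a uniform limit of billiard trajectories.
\end{theorem}
\begin{proof}
Let $\mathcal Z$ be such a component. Fix charts at $\rho$ and $\rho'$. Let $\eta>0$ be so small that (H2) holds for all sufficiently short segments $C$. This is possible because $\tau$ increases along rays.

\step{1}{Isolating the component}
Let $\mathcal H$ be the compact space of rays from $\rho$ to $\rho'$ with length in $[T/2,2T]$. By Proposition \ref{pr_length}, $\mathcal Z$ is also a component of $\mathcal H$. In a compact metric space, a component is the intersection of its open and closed neighborhoods. Hence there is an open and closed set $\W_0\subset\mathcal H$ that contains $\mathcal Z$ and lies within $\eta/4$ of it. Choose $\delta\in(0,\eta/4)$ such that $\W_0$ has distance greater than $3\delta$ from $\mathcal H\setminus\W_0$.

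If $C$ and $C'$ are short enough, then by compactness every chord with length in $[T/2,2T]$ lies within $\delta$ of $\mathcal H$. The chords within $\delta$ of $\W_0$ then form a set $\W$ that satisfies (H3).

\step{2}{Choosing the segments}
On a section, the Liouville measure induces a measure equivalent to Lebesgue measure in $\zeta$, which is preserved along billiard trajectories. Thus almost every point of a section is regular. Choose a regular state $\rho_1\in\Sigma$, close to $\rho$, whose trajectory does not pass through $\rho'$. Up to time $2T$ this trajectory meets $\Sigma'$ near $\rho'$ finitely many times. So it misses $C'$ if $C'$ is short enough.

The segment $C$ is a null set in $\Sigma$. We can therefore choose a regular state $\rho_1'\in\Sigma'$, arbitrarily close to $\rho'$, whose trajectory never meets $C$. Since rays through regular states are unique, (H1) holds.

\step{3}{Conclusion}
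Proposition \ref{pr_ext} gives a tame ray $\beta\in\W$. Take regular states converging to $\beta(0)$. By compactness and Lemma \ref{le_unique}, their trajectories converge to $\beta$. Hence there is a billiard trajectory within $\eta$ of $\mathcal Z$. We let $\eta\to0$ and pass to a subsequence. By equicontinuity, the trajectories may be shortened or prolonged to have length exactly $T$.
\end{proof}

Theorem \ref{th_main} follows, since generalized geodesics are rays.

\begin{rem}\label{rem_one}
Suppose that $\gamma$ has contact of infinite order at one time only. By forward and backward uniqueness \cite[Corollary 24.3.10]{H}, it is the only generalized geodesic with its two end states and its length. In this case the trajectories in Theorem \ref{th_main} converge to $\gamma$ uniformly, whichever branches $\gamma$ takes before and after the contact.
\end{rem}

\section{Beams and the wave group}\label{sec_waves}

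\subsection{Known results}
We use the following two facts.

(MS) If $f\in L^2(M)$ is compactly supported in the interior, then every interior state in $\WF(U(T)f)$ is the end of a generalized geodesic of length $T$ that starts in $\WF(f)$. Uniform limits of generalized geodesics are generalized geodesics. See \cite{MS1,MS2} and \cite[Chapter 24]{H}.

(GB) Let $c:[0,T]\to Y$ be a billiard trajectory with interior end states. Let $f_\lambda$ be the $L^2$-normalized Gaussian packet of frequency $\lambda$ centered at $c(0)$, cut off to a small fixed neighborhood. Then $U(T)f_\lambda$ is a Gaussian beam centered at $c(T)$, up to $O(\lambda^{-\infty})$ in $C^\infty(M)$. See \cite{R82,KKL}.

\subsection{Proof of Theorem \ref{th_waves}}
The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) is (MS).

\step{1}{Beams with prescribed ends}
Assume (a), and take $\gamma_n$ from Theorem \ref{th_main}. Let $f_n$ be the packet of (GB) for $\gamma_n$, with frequency $\lambda_n\geq2^n$. We may take these packets supported in a fixed compact subset of the interior. The trajectory is chosen first, and $\lambda_n$ can then be as large as we wish. By a diagonal choice we arrange the following.
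\begin{itemize}
\item $|\langle f_n,f_k\rangle|\le 4^{-n-k}$ for $n\ne k$.
\item If $Q$ is a microlocal cutoff supported away from $\rho$, then $\sum_n Qf_n$ converges absolutely in every $C^k$.
\item The same holds for $\sum_nQU(T)f_n$ if $Q$ is supported away from $\rho'$, or is a cutoff to a thin collar.
\item For $A,B$ as in the theorem, $(A-a(\rho))f_n\to0$ and $(B-b(\rho'))U(T)f_n\to0$ in $L^2$.
\end{itemize}
Put $f=\sum_nn^{-2}f_n$. Then $f$ is smooth away from $\rho$, and $U(T)f$ is smooth away from $\rho'$, up to the boundary. On the other hand, $|\langle f,f_n\rangle|\geq n^{-2}/2$ for large $n$, while $\|f_n\|_{H^{-1}}=O(\lambda_n^{-1})$. So $f\notin H^1_0$, and therefore $U(T)f\notin H^1_0$. Both wavefront sets are thus nonempty, which proves (c).

\step{2}{The lower bound in \eqref{eq_ess}}
Let $m$ be the maximum in \eqref{eq_ess}. It is attained by compactness. If $m>0$, a maximizer has interior ends, and we apply Step 1 to it. The $f_n$ are unit vectors tending weakly to zero, and $\|BU(T)Af_n\|\to m$.

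\step{3}{The upper bound in \eqref{eq_ess}}
Let $f_n$ be any sequence of unit vectors tending weakly to zero. After passing to a subsequence, let $\omega$ and $\omega'$ be the interior microlocal defect measures of $f_n$ and $U(T)Af_n$. Fix $s,\varepsilon>0$. Modulo a compact operator, write $A=A_1+A_2$. Here $A_1$ has a symbol bounded by $|a|$ and supported in $\{|a|\le m/s+2\varepsilon\}$, and $A_2$ has microsupport in $\{|a|\ge m/s+\varepsilon\}$.

No generalized geodesic of length $T$ leads from the latter set to a small neighborhood of $\{|b|\ge s\}$. By (MS) and the closed graph theorem, $U(T)A_2$ is compact microlocally in that neighborhood. Since $U(T)$ is unitary, letting $\varepsilon\to0$ gives
\[
\omega'(\{|b|\ge s\})\le\int_{\{|a|\le m/s\}}|a|^2\,d\omega.
\]
Integrating against $2s\,ds$, we obtain $\int|b|^2d\omega'\le m^2$. Hence $\lim\|BU(T)Af_n\|\le m$ along the subsequence. \qed

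\subsection{Proof of Corollary \ref{co_lp}}
Clearly $\ell(R)\le\ell_{\rm gen}(R)$. Let $\gamma$ be a generalized geodesic in $\overline{B_R}$. Since $c=1$ near the circle $\partial B_R$, only the ends of $\gamma$ can lie on it. After an arbitrarily small shortening, they lie in $B_R$.

We apply Theorem \ref{th_main} on $\overline\Omega\cap\overline{B_{R'}}$, with $R'$ so large that the outer circle is out of reach. This gives a billiard trajectory of the same length with both ends in $B_R$. A trajectory that leaves $\overline{B_R}$ never returns, so this one stays inside. Hence $\ell_{\rm gen}(R)\le\ell(R)$.

Now let $c=1$. Uniform decay means that, for data supported in $B_R$, the energy in $B_R$ at time $t$ is at most $p(t)$ times the initial energy, where $p(t)\to0$. It fails if $\ell(R)=\infty$ \cite{R69,R82}. It holds if $\ell_{\rm gen}(R)<\infty$ \cite{M79,R79,MS2}. \qed

\section{Proof of the extremal principle}\label{sec_proof}

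Let $\beta:[0,L]\to Y$ maximize $\sigma$ on $\W$, and put $\sigma_*=\sigma(\beta)$. By (H1), $\sigma_*<1$ and $\beta(L)\ne\rho_1'$. Suppose that $\beta$ is not tame. Let $t_0$ be its first singular time, and let $\Psi$ be the tube of Lemma \ref{le_tube} for the charts at $\rho$ and $\rho'$.

Let $X$ be the space of rays $\alpha:[0,2T]\to Y$ that start in $C$ and have $\sigma(\alpha)\ge\sigma_*$. Let $X^+\subset X$ be the subset where $\sigma>\sigma_*$. Lemma \ref{le_funnel} applies to $X$. It also shows that $X^+$ is connected, being the increasing union of the connected sets $\{\sigma\ge\sigma_*+\varepsilon\}$.

We shall define a winding angle of $\alpha\in X^+$ around $\beta$, and show that it is both bounded and unbounded. Some care is needed because $\alpha$ may leave the tube and come back, or pass through it several times.

\step{1}{The relevant meetings}
Let
\[
Z=\{(\alpha,s,t)\in X\times[0,2T]\times[0,L]:\ \alpha(s)=\beta(t)\}.
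\]
To a point of $Z$ we assign the chord that follows $\alpha$ on $[0,s]$ and then $\beta$ on $[t,L]$. This assignment is continuous. Let $Z_0$ be the set of points whose chord belongs to $\W$. By (H3), $Z_0$ is compact and open in $Z$, and $|s-t|<2\eta$ on it. In particular $s<2T$. By (H2), $s=0$ if and only if $t=0$ on $Z_0$. By the maximality of $\sigma_*$,
\begin{equation}\label{eq_nozero}
(\alpha,s,t)\in Z_0\quad\Longrightarrow\quad\sigma(\alpha)=\sigma_*.
\end{equation}

\step{2}{A global defining function}
Fix $(\alpha,t)\in X\times[0,L]$. There are finitely many $s_1,\dots,s_k$ with $(\alpha,s_i,t)\in Z_0$, possibly none. By Lemma \ref{le_tube}(i), for $(\alpha',t')$ near $(\alpha,t)$ there is a unique $s_i'$ near $s_i$ such that
\[
\alpha'(s_i')=\Psi(t',z_i)
\]
for some small $z_i=z_i(\alpha',t')$. Both $s_i'$ and $z_i$ are continuous. This includes the case $t=s_i=0$, because all rays of $X$ start on $\Sigma$. Since $Z_0$ is compact and open in $Z$, the points of $Z_0$ over a small neighborhood of $(\alpha,t)$ are exactly the $(\alpha',s_i',t')$ with $z_i=0$.

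On this neighborhood consider the product $z_1\cdots z_k$. At a point common to two such neighborhoods, the factors that vanish are the same germs in both products, since they correspond to the points of $Z_0$ above it. Cancelling them, we obtain continuous nonvanishing transition functions, which satisfy the cocycle condition. The products thus form a section of a complex line bundle over $X\times[0,L]$. By Lemma \ref{le_funnel}(iii), this bundle is trivial. Hence there is a continuous function $\Phi:X\times[0,L]\to\C$ such that, locally,
\begin{equation}\label{eq_Phi}
\Phi=u\,z_1\cdots z_k,\qquad u\text{ continuous and nonvanishing}.
\end{equation}
By \eqref{eq_nozero}, $\Phi$ has no zeros on $X^+\times[0,L]$. For $\alpha\in X^+$, let $\Theta(\alpha)$ be the increment of $\arg\Phi(\alpha,t)$ over $0\le t\le L$. The function $\Theta$ is continuous on $X^+$.

\step{3}{The argument at the initial time}
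The points of $Z_0$ with $t=0$ are the $(\alpha,0,0)$ with $\sigma(\alpha)=\sigma_*$. Near such an $\alpha$, the only factor in \eqref{eq_Phi} at $t=0$ is $\zeta(\alpha'(0))-\zeta(\beta(0))$. This is a constant multiple of $\sigma(\alpha')-\sigma_*$. Therefore
\begin{equation}\label{eq_start}
\Phi(\cdot,0)=u_0\,(\sigma-\sigma_*),
\end{equation}
with $u_0$ continuous and nonvanishing on $X$.

\step{4}{The argument at the final time}
Let $I=[\beta(L),\rho_1']\subset C'$. On $\Sigma'\setminus\{\rho_1'\}$ define
\[
\phi_0=\frac{\zeta-\zeta(\beta(L))}{\zeta-\zeta(\rho_1')}.
\]
Off $I$, this function takes values in $\C\setminus(-\infty,0]$.

The pairs $(\alpha,s)\in X\times[0,2T]$ with $\alpha(s)\in I$ form a compact set $E$. Those for which $\alpha|_{[0,s]}\in\W$ form an open and closed subset $E_0$. Let $O$ be a thin compact neighborhood of $I$ in $\Sigma'$. The compact sets $\{(\alpha,s):\alpha(s)\in O\}$ decrease to $E$ as $O$ shrinks. So, for thin $O$, this set has an open and closed subset $E_1$ with $E_1\cap E=E_0$, on which $0<s<2T$.

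Let $\chi$ be continuous, with values in $[0,1]$, equal to $1$ near $I$ and supported in the interior of $O$. Put $\phi=\phi_0$ near $I$, and $\phi=\exp(\chi\operatorname{Log}\phi_0)$ off $I$. Define
\[
\Xi(\alpha)=\prod_{s:\ (\alpha,s)\in E_1}\phi(\alpha(s)),\qquad\alpha\in X.
\]
By (H1), no ray of $X$ passes through the pole $\rho_1'$. The number of factors is bounded, because $\tau$ increases along rays. As $\alpha$ varies, factors appear or disappear only at $\partial O$, where $\phi=1$. Hence $\Xi$ is continuous.

The vanishing factors of $\Xi$ correspond exactly to the points of $Z_0$ with $t=L$. Near them, each is a nonvanishing multiple of the corresponding $z_i$. Thus
\begin{equation}\label{eq_end}
\Phi(\cdot,L)=u_1\,\Xi,
\end{equation}
with $u_1$ continuous and nonvanishing on $X$.

If $\alpha\in X^+$, no pair $(\alpha,s)$ lies in $E_0$, again by the maximality of $\sigma_*$. So every factor of $\Xi(\alpha)$ is evaluated off $I$. It follows that
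\[
\vartheta(\alpha)=\sum_{s:\ (\alpha,s)\in E_1}\chi(\alpha(s))\operatorname{Arg}\phi_0(\alpha(s))
\]
is a bounded continuous argument of $\Xi$ on $X^+$.

\step{5}{The angle $\Theta$ is bounded}
By Lemma \ref{le_funnel}(ii), $u_0$ and $u_1$ have continuous logarithms on the compact space $X$. By \eqref{eq_start} and \eqref{eq_end}, the continuous function
\[
\Theta-\vartheta-\operatorname{Im}\log u_1+\operatorname{Im}\log u_0
\]
takes values in $2\pi\mathbb Z$ on $X^+$. Since $X^+$ is connected, it is constant. Hence $\Theta$ is bounded.

\step{6}{The angle $\Theta$ is unbounded}
Choose $\alpha_n\in X^+$ with $\sigma(\alpha_n)\to\sigma_*$. We may assume that $\alpha_n\to\alpha\in X$. Then $\alpha(0)=\beta(0)$, so $\alpha=\beta$ on $[0,t_0]$. The chord assigned to $(\alpha,t_0,t_0)$ is $\beta$ itself, and therefore $(\alpha,t_0,t_0)\in Z_0$.

Cover $\{\alpha\}\times[0,L]$ by finitely many neighborhoods on which \eqref{eq_Phi} holds, one of them centered at $(\alpha,t_0)$. Divide $[0,L]$ into closed intervals subordinate to this cover. We may assume that one of them, $J$, is a small neighborhood of $t_0$ in $[0,L]$ and is assigned to the neighborhood centered at $(\alpha,t_0)$. For large $n$, the same division and the same factorizations serve for $\alpha_n$.

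On each interval, the increment of $\arg u(\alpha_n,\cdot)$ converges as $n\to\infty$. Each $z_i(\alpha_n,\cdot)$ is the nonvanishing transverse coordinate of a piece of $\alpha_n$ in the tube. By Lemma \ref{le_tube}(iii), the increment of its argument is at most $C_\beta$.

On $J$, one of the factors comes from $(\alpha,t_0,t_0)$. It equals $\zeta(\alpha_n)-\zeta(\beta)$ in a collar chart. By Lemma \ref{le_div}, the number of coincidences over $J$ tends to infinity. By Lemma \ref{le_wind}, the increment of the argument of this factor tends to $-\infty$.

Hence $\Theta(\alpha_n)\to-\infty$, which contradicts Step 5. This proves Proposition \ref{pr_ext}. \qed

\appendix
\section{Proof of Lemma \ref{le_basic}}\label{app}

Part (i) is immediate. When two rays are joined at a transversal boundary state, the reflection is accounted for by an atom of the reaction.

For (ii), the first equation in \eqref{eq_collar} and the bound $|\dot r|\le1$ give $\mu(I)\le2+C|I|$ on any time interval $I$ spent in the collar. So the velocities have uniformly bounded variation. The functions
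\[
r,\qquad y,\qquad \dot y,\qquad \dot r^2=1-G^2\dot y^2,\qquad r\dot r
\]
are uniformly Lipschitz, the last one because $r\mu=0$. They serve as coordinates for $Y$ in the collar, which gives equicontinuity.

By the theorems of Arzel\`a--Ascoli and Helly, a sequence of rays has a subsequence along which the curves converge uniformly in $Y$, the velocities converge almost everywhere, and the reactions converge weakly. The equation, the unit speed, and the conditions on $\mu$ pass to the limit. All these bounds are uniform for a smoothly convergent sequence of metrics.

For (iii), we use the definition in \cite[\S24.3]{H}. A generalized geodesic satisfies the last two equations in \eqref{eq_collar}. Consider the function
\[
\dot r(t)-\int^tGG_r\dot y^2\,ds.
\]
It jumps upward at the transversal reflections, which are isolated, and is differentiable at all other times. Its derivative is zero at interior and diffractive points. At the remaining glancing points the derivative is $-GG_r\dot y^2\ge0$. The function is therefore nondecreasing, and it is locally constant where $r>0$. Its distributional derivative is the required measure $\mu$. \qed

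\section{Table of notation}\label{app_not}
\begin{center}
\begin{tabular}{lp{8.6cm}l}
\toprule
Symbol & Description & Section\\
\midrule
$Y$ & Space of states & 1.2\\
$U(t)$ & Dirichlet half-wave group & 1.2\\
$(r,y)$ & Collar coordinates on $M$ & 1.5\\
$\mu$ & Reaction of a ray & 2.1\\
$(\tau,\zeta)$ & Chart on $Y$ & 3.1\\
$t_0$ & First singular time & 3.2\\
$\Psi$, $z$ & Tube around a ray, and its transverse coordinate & 3.3\\
$C$, $C'$, $\sigma$ & Initial and final segments, and the parameter on $C$ & 5.1\\
$\W$ & Isolated set of chords & 5.1\\
$\Phi$, $\Theta$ & Defining function and winding angle & 7\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
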